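\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\renewcommand{\thetheorem}{\Alph{theorem}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\kb}{\overline{k}}
\newcommand{\Fb}{\overline{F}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Inn}{Inn}
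\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Lie}{Lie}

\begin{document}

\title[Fundamental groups of singular local rings]{The Grothendieck conjecture for local rings of singular varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the local ring at any point of any variety over a finitely generated field of characteristic zero is determined, up to seminormalization, by its \'etale fundamental group as an abstract profinite group.
There is no restriction on the dimension or on the singularity, and the ambiguity of seminormalization is unavoidable.
More generally, every open homomorphism to such a group from the fundamental group of a seminormal scheme essentially of finite type over $\Q$ is induced by a unique morphism of schemes.
This extends birational anabelian geometry in characteristic zero from fields to local rings.
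We also prove a relative version over sub-$p$-adic fields, and show that every point of an irreducible seminormal variety has a basis of Zariski neighborhoods, belonging to an explicit class, within which fundamental groups determine isomorphism classes.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

A finitely generated field of characteristic zero is determined by its absolute Galois group.
This is due to Neukirch and Uchida for number fields \cite{U} and to Pop in general \cite{P}, and Mochizuki proved a relative version for open homomorphisms \cite{M}.
Grothendieck also predicted that a smooth variety is covered by open subschemes which are determined by their fundamental groups \cite{G}.
This was proved by Schmidt and Stix \cite{SS}, and Hoshi gave another proof \cite{H}.
All of these results concern regular schemes.

For singular schemes, two kinds of results are known.
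First, Murotani \cite{Mu} showed, over various base fields and under conditions on the components, that the tame fundamental group of a singular curve determines the \emph{normalization} of the curve.
His argument rests on a free product decomposition which is special to dimension one, and it does not recover the singular points.
Second, Voevodsky \cite{V}, Carlson--Haine--Wolf \cite{CHW} and Carlson--Stix \cite{CS} reconstructed normal and seminormal varieties from their \emph{\'etale topoi}.
The topos is a much larger datum than the fundamental group; for instance, it contains the Zariski topological space.

This leaves open whether the fundamental group alone can determine a singularity.
There is one evident limitation (cf.\ \cite[\S2]{Mu}): seminormalization is a universal homeomorphism, so it does not change the fundamental group.
We show that, for Zariski local rings in characteristic zero, this is the only limitation.

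To state the results, let $\cS_k$ be the class of connected reduced schemes which are essentially of finite type over a field $k$ of characteristic zero, and write $\Pi_X$ for the \'etale fundamental group of $X\in\cS_k$ (cf.\ \S\ref{NC}).
The class $\cS_\Q$ contains all connected reduced varieties over finitely generated extensions of $\Q$, as well as the spectra of their local rings.
These schemes may be reducible.

\begin{theorem}[cf.\ Theorem \ref{absolute}]\label{mainA}
Let $X,Y\in\cS_\Q$.
Suppose that $X$ is semilocal and that $Y$ is seminormal.
Then the following hold:
\begin{enumerate}
\item[(i)] Every open homomorphism of profinite groups $\Pi_Y\to\Pi_X$ is induced by a unique morphism of schemes $Y\to X$.
\item[(ii)] If both $X$ and $Y$ are semilocal and seminormal, then the natural map
\[\Isom(Y,X)\longrightarrow\Isom(\Pi_Y,\Pi_X)/\Inn(\Pi_X)\]
is bijective.
\end{enumerate}
In particular, two local rings essentially of finite type over $\Q$ have isomorphic \'etale fundamental groups if and only if their seminormalizations are isomorphic.
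\end{theorem}

The statement is absolute: neither a base field nor a geometric subgroup is part of the data.
For example, if $x$ is a point of a normal variety $V$ over a number field, then the profinite group $\pi_1(\Spec\cO_{V,x})$ determines the ring $\cO_{V,x}$.
It therefore determines whether $x$ is singular, as well as the multiplicity and the analytic type of the singularity.
When $X$ and $Y$ are spectra of fields, (ii) is the theorem of Neukirch--Uchida--Pop in characteristic zero, and (i) is the absolute Hom-form of Grothendieck's birational conjecture.

Over a fixed sub-$p$-adic field we obtain the following.
Here $\kappa(u)$ denotes the Kummer class of a unit $u$, and $X_N$ denotes the covering of $X$ corresponding to $N\subset\Pi_X$.

\begin{theorem}[cf.\ Theorem \ref{relative}]\label{mainB}
Let $k$ be a sub-$p$-adic field and $X,Y\in\cS_k$.
Suppose that $X$ is semilocal and that $Y$ is seminormal.
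Let $\phi:\Pi_Y\to\Pi_X$ be a homomorphism over $G_k$.
\begin{enumerate}
\item[(i)] If $\phi$ is open, then it is induced by a unique $k$-morphism $Y\to X$.
\item[(ii)] Suppose that $k$ is a $p$-adic local field, and let $\phi$ be arbitrary.
Then $\phi$ is induced by a $k$-morphism if and only if, for every open normal subgroup $N\subset\Pi_X$ and every function $u$ on $X_N$ such that $u$ and $1-u$ are units, the pull-back of $\kappa(u)$ to $\phi^{-1}(N)$ is nonzero.
\end{enumerate}
\end{theorem}

The determination of isomorphism classes already takes place on neighborhoods of finite type.
We call an affine scheme \emph{tripodal} if its ring is presented by the solutions of the unit equation $u+v=1$ and the multiplicative relations among them (cf.\ Definition \ref{deftrip}).

\begin{theorem}[cf.\ Proposition \ref{nbhd} and Theorem \ref{finitetype}]\label{mainC}
The following hold:
\begin{enumerate}
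\item[(i)] Every point of an integral variety over a finitely generated extension of $\Q$ has a basis of tripodal open neighborhoods.
\item[(ii)] If $X,Y\in\cS_\Q$ are tripodal and seminormal, then the natural map
\[\Isom(Y,X)\longrightarrow\Isom(\Pi_Y,\Pi_X)/\Inn(\Pi_X)\]
has a retraction compatible with composition.
In particular, $\Pi_X\simeq\Pi_Y$ if and only if $X\simeq Y$.
\end{enumerate}
\end{theorem}

We do not prove that the map in Theorem \ref{mainC} (ii) is surjective, and we do not treat positive residue characteristic.

The proofs use two theorems from recent preprints of OpenAI.
One is the $p$-adic section conjecture for smooth proper curves \cite{O1}, on which Theorems \ref{mainA}, \ref{mainB} and \ref{mainC} (ii) depend.
The other is Uchida's conjecture for number fields \cite{O2}, which we need only for the absolute statements about homomorphisms that are not isomorphisms.
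They are stated as Theorems \ref{SC} and \ref{Uchida}.

The main difficulty caused by singularities is that the decomposition group of an irreducible component of $Y$ may have infinite index in $\Pi_Y$.
Thus an open homomorphism from $\Pi_Y$ need not be open on any component, and the theorems of \cite{M} do not apply to the normalization.
Unlike \cite{Mu}, we do not try to characterize these decomposition groups.
Instead, over $p$-adic local fields, we classify \emph{all} Galois-compatible homomorphisms from $\Pi_Y$ to the fundamental group of $\mathbb{P}^1\setminus\{0,1,\infty\}$.
This shows that $\phi$ transports solutions of the unit equation, and a semilocal $\Q$-algebra is presented by such solutions.
A second difficulty arises in the absolute case, where the geometric subgroup of $\Pi_Y$ is in general not finitely generated.
We prove that it is killed by every open homomorphism to $G_\Q$, by using cohomology with coefficients in high Tate twists.

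Several ideas come from earlier work.
The reduction to $\mathbb{P}^1\setminus\{0,1,\infty\}$ is used for topoi in \cite{CS}, which also proves that a point-theoretic homomorphism between fundamental groups of hyperbolic curves is either open or has image in a decomposition group.
The recovery of a point from $p$-adic Hodge theory and the canonical embedding goes back to \cite{M}.
The encoding of rings by three-term relations goes back to von Staudt and Mn\"ev, and Definition \ref{deftrip} is modeled on the lift of a partial field in \cite{PZ}.

In \S\ref{fields}, we study homomorphisms from Galois groups of $p$-adic function fields to the fundamental group of $\mathbb{P}^1\setminus\{0,1,\infty\}$.
In \S\ref{singular}, we pass from fields to seminormal schemes.
In \S\ref{rings}, we introduce tripodal rings and prove Theorem \ref{mainB} and Theorem \ref{mainC} (i).
In \S\ref{abs}, we recover the geometric subgroup and prove the remaining statements.

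\setcounter{section}{-1}

\section{Notations and conventions}\label{NC}

\noindent{\bf Fields and groups:}

All fields have characteristic zero.
For a field $k$, we fix an algebraic closure $\kb$ and set $G_k:=\Gal(\kb/k)$.
A \emph{$p$-adic local field} is a finite extension of $\Q_p$.
A \emph{sub-$p$-adic field} is a subfield of a finitely generated extension of $\Q_p$.
Such a field $F$ satisfies $\bigcap_n(F^\times)^n=\{1\}$, and its finitely generated extensions are again sub-$p$-adic.
Homomorphisms and cohomology of profinite groups are continuous.
A homomorphism is \emph{open} if its image is open.

\medskip
\noindent{\bf Schemes:}

A separated $k$-scheme is \emph{essentially of finite type} if it has a finite open covering by spectra of localizations of finitely generated $k$-algebras.
We write $\cS_k$ for the class of such schemes which are nonempty, connected and reduced.
A scheme is \emph{semilocal} if it is the spectrum of a ring with finitely many maximal ideals.

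A scheme $Y\in\cS_k$ is \emph{seminormal} if every finite bijective morphism $Y'\to Y$, with $Y'$ reduced and with trivial residue field extensions, is an isomorphism.
Normal schemes are seminormal.
Seminormality is preserved by \'etale morphisms and, in characteristic zero, by extensions of the base field (cf.\ \cite[\S5]{GT}).

\medskip
\noindent{\bf Fundamental groups:}

For $X\in\cS_k$, we fix a universal profinite \'etale covering $\wt X\to X$.
The functions on $\wt X$ which are algebraic over $k$ form an algebraic closure of $k$, and we identify it with $\kb$.
We write
\begin{itemize}
\item $\Pi_X:=\Aut(\wt X/X)$, acting on functions by $g\cdot a=a\circ g^{-1}$;
\item $\pr:\Pi_X\to G_k$ for the resulting homomorphism, which is open;
\item $\Delta_X$ for the kernel of $\pr$;
\item $X_N:=\wt X/N$ for an open subgroup $N\subset\Pi_X$.
\end{itemize}
For $X=\Spec F$, we write $G_F$ and $\Delta_F$.

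Let $\phi:\Pi_Y\to\Pi_X$ be a homomorphism.
A morphism $\xi:\wt Y\to\wt X$ is \emph{equivariant} if $\xi\circ g=\phi(g)\circ\xi$ for all $g\in\Pi_Y$.
Such a $\xi$ lies over a morphism $f:Y\to X$, and we say that $\phi$ is \emph{induced by} $f$.
The homomorphisms induced by $f$ form one $\Pi_X$-conjugacy class.
When we work with homomorphisms \emph{over $G_k$} (i.e., compatible with $\pr$), we require $\xi$ to be a $\kb$-morphism, and call $\phi$ \emph{geometric} if such a $\xi$ exists.

The Kummer map is denoted by $\kappa:\cO(X)^\times\to H^1(\Pi_X,\wh\Z(1))$.
It is injective if $k$ is sub-$p$-adic.
If a homomorphism $\phi$ over $G_k$ is induced by $f$, then
\begin{equation}\label{kummer}
\kappa(f^*u)=\phi^*\kappa(u)\qquad(u\in\cO(X)^\times).
\end{equation}

\medskip
\noindent{\bf The tripod:}

Set $\T:=\mathbb{P}^1_k\setminus\{0,1,\infty\}$, with coordinate $t$.
Thus $\T(R)$ is the set of $u\in R$ such that $u$ and $1-u$ are units.
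We write $\wh\T$ for the normalization of $\mathbb{P}^1_k$ in $\wt\T$.
The points of $\wh\T\setminus\wt\T$ are called \emph{cusps}.

\section{Homomorphisms from Galois groups of $p$-adic function fields}\label{fields}

In this section, $k$ is a $p$-adic local field.
We start from the following theorem.

\begin{Thm}[{\cite[Theorem 1.1]{O1}}]\label{SC}
Let $C$ be a smooth proper geometrically connected curve of genus at least two over a $p$-adic local field $k$.
Then the natural map from $C(k)$ to the set of $\Delta_C$-conjugacy classes of sections of $\Pi_C\to G_k$ is bijective.
\end{Thm}

We also need some standard facts.
For a semi-abelian variety $B$ over $k$, let $T_B$ be its full Tate module.
For a finite extension $k'/k$, let $\delta:B(k')\to H^1(G_{k'},T_B)$ be the Kummer map.
It is a continuous injection into a profinite group.
Let $\alpha:T_B\to T_{B'}$ be a $G_k$-equivariant homomorphism.
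\begin{enumerate}
\item[(F1)] The map $\alpha\otimes\Q/\Z$ is a homomorphism between the groups of torsion points, again denoted by $\alpha$.
For a torsion point $P$, we have $\alpha_*\delta(P)=\delta(\alpha(P))$.
\item[(F2)] If $B$ and $B'$ are abelian varieties, there is a $k$-linear map $\lambda:\Lie B\to\Lie B'$ such that $\alpha_*\delta(P)=\delta(Q)$ implies $\log Q=\lambda(\log P)$.
Indeed, $\Lie B=D_{\mathrm{dR}}(V_pB)/\mathrm{Fil}^0$, and the rational $p$-part of $\delta$ is the composite of $\log$ with the Bloch--Kato exponential, which is functorial in $V_pB$ and injective \cite[Examples 3.10.1 and 3.11]{BK}.
\item[(F3)] A curve of genus at least two, embedded in its Jacobian by means of any base point, contains only finitely many torsion points \cite{R}.
\end{enumerate}

For an open normal subgroup $N\subset\Pi_\T$, set $C_N:=\wh\T/N$ and $\overline C_N:=\wh\T/(N\cap\Delta_\T)$.
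The latter is a smooth projective connected curve over $\kb$.
Let $\cN$ be the cofinal set of those $N$ for which $\overline C_N$ dominates the Fermat quartic.
For $N\in\cN$, the curve $\overline C_N$ has genus at least three and is not hyperelliptic.
We have
\[\wh\T=\varprojlim_{N\in\cN}C_N=\varprojlim_{N\in\cN}\overline C_N.\]
A \emph{quasi-section} of a profinite group over $G_k$ is a closed subgroup which maps isomorphically onto an open subgroup of $G_k$.

\begin{Lem}\label{fixed}
Every quasi-section $H\subset\Pi_\T$ fixes exactly one closed point $x(H)$ of $\wh\T$.
\end{Lem}

\begin{proof}
Let $N\in\cN$.
The universal covering of $C_N$ is a quotient of $\wh\T$ on which $\Pi_\T$ acts.
Every open subgroup of $H\cap N$ gives a section of the fundamental group of a model of $\overline C_N$ over a finite extension of $k$.
By Theorem \ref{SC}, there is exactly one closed point $x_N(H)$ of $\overline C_N$ with the following property: some point above it in the universal covering is fixed by an open subgroup of $H$.
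By this characterization, the points $x_N(H)$ are fixed by $H$ and are compatible as $N$ varies.
They define a closed point of $\wh\T$ fixed by $H$.
Conversely, any closed point fixed by $H$ maps to $x_N(H)$ for every $N$.
\end{proof}

\begin{Prop}\label{fieldcase}
Let $F$ be a finitely generated extension of $k$ and $\phi:G_F\to\Pi_\T$ any homomorphism over $G_k$.
Then there is a unique equivariant $\kb$-morphism $\xi:\Spec\Fb\to\wh\T$.
\end{Prop}

\begin{proof}
\emph{Step 1: Reduction to a single curve.}
By a \emph{test pair} we mean a pair $(\cO,H)$, where $\cO\supset\kb$ is a valuation ring of $\Fb$ with residue field $\kb$, and $H\subset G_F$ is a quasi-section which stabilizes $\cO$.

Test pairs are obtained as follows.
Let $V$ be a smooth projective model, of dimension $d$, of a finite extension of $F$, regarded over its field of constants.
Let $y\in V(k')$ be a point over a finite extension $k'\subset\kb$ of that field.
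A regular system of parameters at $y$ embeds the function field of $V_{k'}$ in $E:=k'((t_1))\cdots((t_d))$.
Extend this to a $\kb$-embedding $\Fb\subset\overline E$.
We obtain a homomorphism
\begin{equation}\label{laurent}
G_E\simeq\wh\Z(1)^d\rtimes G_{k'}\longrightarrow G_F.
\end{equation}
The rank $d$ valuation of $\overline E$, together with any section of $G_E\to G_{k'}$, gives a test pair with center $y$.

A $\kb$-morphism $\xi$ from $\Spec\Fb$ to $\wh\T$ or to $\overline C_N$ extends to $\Spec\cO$.
We write $\xi(\cO)$ for the image of the closed point.
We claim that, for each $N\in\cN$, there is a unique $\kb$-morphism $\xi_N:\Spec\Fb\to\overline C_N$ such that
\begin{equation}\label{test}
\xi_N(\cO)=x_N(\phi(H))\quad\text{for all test pairs }(\cO,H).
\end{equation}
The claim implies the proposition.
Indeed, since $G_F$ permutes the test pairs, uniqueness shows that the $\xi_N$ are equivariant and compatible.
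Conversely, if $\xi$ is equivariant, then $\xi(\cO)$ is fixed by $\phi(H)$.
Hence the projections of $\xi$ satisfy (\ref{test}), by Lemma \ref{fixed}.

Any two candidates for $\xi_N$ come from morphisms $V_{\kb}\to\overline C_N$ for some $V$ as above.
By (\ref{test}), these agree at all closed points.
This proves uniqueness.

For existence, note that $x_N(\phi(H))$ is unchanged if $H$ is replaced by an open subgroup.
We may thus replace $F$ and $k$ by finite extensions.
So we assume that $\overline C_N$ has a model $C$ over $k$, that $\phi$ induces a homomorphism $G_F\to\Pi_C$, and that $F$ is the function field of a smooth projective geometrically connected $k$-variety $V$.
Let $A$ be the Albanese variety of $V$, let $J$ be the Jacobian of $C$, and let $\alpha:\Delta_F\to\Delta_C^{\mathrm{ab}}=T_J$ be the induced map.

For a section $s:G_{k'}\to G_F$ over a finite extension $k'$ of $k$, let $c(s)\in C(k')$ be the point given by Theorem \ref{SC}.
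The usual description of the Kummer map by differences of sections (cf.\ \cite[Corollary 71]{S}) gives
\begin{equation}\label{difference}
\delta\bigl(c(s')-c(s)\bigr)=\bigl[\,g\mapsto\alpha(s'(g)s(g)^{-1})\,\bigr]\in H^1(G_{k'},T_J).
\end{equation}

\emph{Step 2: The map $\alpha$ factors through $T_A$.}
Let $\beta:\wh\Z(1)^d\to T_J$ be the restriction of $\alpha$ along (\ref{laurent}), and let $s$ be a section of $G_E\to G_{k'}$.
Let $\zeta\in\mathbb{G}_m^d(\kb)$ be a torsion point.
Over a finite extension of $k'$, we may twist $s$ by the Kummer cocycle of $\zeta$ to obtain a section $s'$.
By (\ref{difference}) and (F1), we have $c(s')-c(s)=\beta(\zeta)$.
Hence the divisible torsion group formed by the points $\beta(\zeta)$ lies in $C-c(s)$.
By (F3) it is finite, hence zero.
Therefore $\beta=0$.

Given a prime divisor of $V_{\kb}$, take for $y$ a smooth point of it and for $t_d$ a local equation.
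We conclude that $\alpha$ kills its inertia groups.
By purity of the branch locus, $\alpha$ factors through $\Delta_V^{\mathrm{ab}}$.
Since $T_J$ is torsion-free, we obtain a $G_k$-equivariant map $\alpha:T_A\to T_J$.

\emph{Step 3: An analytic map.}
Suppose that $s$ belongs to a test pair with center $y\in V(k')$.
Then the image of $s$ in $\Pi_V$ is a section attached to $y$.
By Step 2 and (\ref{difference}), the point $c(s)$ depends only on $y$.
We obtain a map $f:V(\kb)\to C(\kb)$ which sends $V(k')$ to $C(k')$ and satisfies
\begin{equation}\label{alb}
\delta\bigl(f(y')-f(y)\bigr)=\alpha_*\delta(y'-y)\qquad(y,y'\in V(k')).
\end{equation}
Here $y'-y$ denotes the class in $A(k')$.
To prove the claim, it suffices to show that $f$ is a morphism of varieties.

Since $J(k')$ is compact, $\delta$ is a homeomorphism of $J(k')$ onto its image.
So $f$ is continuous on $V(k')$.
By (F2), we have
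\begin{equation}\label{log}
\log\bigl(f(y')-f(y)\bigr)=\lambda\bigl(\log(y'-y)\bigr)
\end{equation}
for a $k$-linear map $\lambda:\Lie A\to\Lie J$.
The logarithm of $J$ has an analytic inverse near the origin, so $f$ is locally analytic on $V(k')$.
Differentiating (\ref{log}) gives $f^*\omega=\lambda^*\omega$ for every $\omega\in H^0(C,\Omega^1)=(\Lie J)^\vee$.
Note that $\lambda^*\omega\in(\Lie A)^\vee=H^0(V,\Omega^1)$ is an algebraic form.

\emph{Step 4: Algebraicity.}
Suppose first that $\lambda\neq0$.
Choose $\omega_0$ with $\lambda^*\omega_0\neq0$, and let $V^\circ\subset V$ be the open set where $\lambda^*\omega_0$ does not vanish.
At each $y\in V^\circ(\kb)$, the form $\omega_0$ does not vanish at $f(y)$, and
\[(\lambda^*\omega)(y)=\frac{\omega}{\omega_0}(f(y))\cdot(\lambda^*\omega_0)(y).\]
Thus every function $(\omega/\omega_0)\circ f$ is regular on $V^\circ$.
As the canonical map of $C$ is a closed immersion, $f$ is a morphism on $V^\circ$.
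A rational map from a smooth variety to $J$ is everywhere defined, so this morphism extends to $V$.
By continuity, the extension agrees with $f$.

Suppose next that $\lambda=0$.
By (\ref{log}), all the differences $f(y')-f(y)$ are torsion.
By (F3), they are killed by one integer $n>0$.
Every torsion point $P$ of $A$ is a sum of classes $y'-y$.
Hence (\ref{alb}) and (F1) give $n\alpha(P)=0$ for all $P$.
It follows that $\alpha=0$, and $f$ is constant by (\ref{alb}).
\end{proof}

\section{Homomorphisms from fundamental groups of seminormal schemes}\label{singular}

We now glue the points given by Proposition \ref{fieldcase}.
The principle that values compatible with specialization define a function on a seminormal scheme is known (cf.\ \cite{HK}); we include the argument that we need.

\begin{Thm}\label{glue}
Let $k$ be a $p$-adic local field, $Y\in\cS_k$ a seminormal scheme, and $\phi:\Pi_Y\to\Pi_\T$ any homomorphism over $G_k$.
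Then there is a unique equivariant $\kb$-morphism $\xi:\wt Y\to\wh\T$.
\end{Thm}

\begin{proof}
Let $F$ be a finitely generated extension of $k$, and let $\wt z:\Spec\Fb\to\wt Y$ lie over an $F$-valued point of $Y$.
It determines an embedding $\kb\subset\Fb$ and a homomorphism $\wt z_*:G_F\to\Pi_Y$.
Let $\xi(\wt z)\in\wh\T(\Fb)$ be the point attached to $\phi\circ\wt z_*$ by Proposition \ref{fieldcase}.
By uniqueness, it is compatible with extensions of $F$, and
\begin{equation}\label{equiv}
\xi(g\wt z)=\phi(g)\xi(\wt z)\qquad(g\in\Pi_Y).
\end{equation}
Any morphism as in the statement takes the value $\xi(\wt z)$ at $\wt z$.
Since $\wt Y$ is reduced and $\wh\T$ is separated, there is at most one such morphism.

Fix $N\in\cN$ and set $Y':=\wt Y/\phi^{-1}(N)$, a seminormal scheme.
For $z\in Y'(F)$, the image of $\xi(\wt z)$ in $C_N$ is independent of the lift $\wt z$ and is $G_F$-invariant.
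It defines a point $\xi_N(z)\in C_N(F)$, functorially in $F$.

These points are compatible with specialization.
To see this, let $R$ be a discrete valuation ring essentially of finite type over $k$, with fraction field $F$ and residue field $F_0$, and let $z\in Y'(R)$.
Choose a valuation ring $\overline R\subset\Fb$ above $R$, with decomposition group $D\subset G_F$.
A lift $\wt z$ of $z_F$ extends to $\Spec\overline R$, and so does $\xi(\wt z)$.
Let $\wt z_0$ be the reduction of $\wt z$.
The restriction of $\wt z_*$ to $D$ is the composite of $D\twoheadrightarrow G_{F_0}$ with $(\wt z_0)_*$.
Thus the reduction of $\xi(\wt z)$ is $G_{F_0}$-equivariant, and by uniqueness it equals $\xi(\wt z_0)$.
In other words, $\xi_N(z_F)\in C_N(F)=C_N(R)$ reduces to $\xi_N(z_{F_0})$.

Let $\Gamma\subset Y'\times_kC_N$ be the reduced closure of the points $(\eta,\xi_N(\eta))$, where $\eta$ runs through the generic points of $Y'$.
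The projection $\Gamma\to Y'$ is proper and surjective.
Let $\gamma\in\Gamma$ be a non-generic point, lying over $y\in Y'$.
Take a component of $\Gamma$ through $\gamma$, blow up the closure of $\gamma$, and normalize.
This gives a discrete valuation ring $R$ as above and a morphism $\Spec R\to\Gamma$ which sends the generic point to some $(\eta,\xi_N(\eta))$ and the closed point to $\gamma$.
By the preceding paragraph, $\gamma$ is the point $(y,\xi_N(y))$.

Thus $\Gamma\to Y'$ is bijective, hence finite, and its residue field extensions are trivial.
By seminormality, it is an isomorphism.
So there is a morphism $Y'\to C_N$ inducing $\xi_N$ on field-valued points.
These morphisms are compatible as $N$ varies.
Their limit is a $\kb$-morphism $\wt Y\to\wh\T$, which is equivariant by (\ref{equiv}).
\end{proof}

\begin{Cor}\label{dichotomy}
In the situation of Theorem \ref{glue}, one of the following holds:
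\begin{enumerate}
\item[(a)] $\phi$ is geometric.
\item[(b)] $\phi(\Pi_Y)$ fixes a cusp.
In this case, $\phi(\Delta_Y)$ is procyclic, and $\phi^*\kappa(u)=0$ for some $u\in\{t,\,1-t,\,1-t^{-1}\}$.
\end{enumerate}
\end{Cor}

\begin{proof}
Let $f:Y\to\mathbb{P}^1_k$ be the morphism induced by $\xi$.
If $f$ factors through $\T$, then (a) holds.
Otherwise, by symmetry, we may assume that $f(y)=0$ for some $y\in Y$.
Pulling back the roots of $t$ by $\xi$, we see that $f^*t$ is an $n$-th power of a non-unit in the strict henselization of $\cO_{Y,y}$, for every $n$.
By Krull's intersection theorem, $f^*t$ vanishes near $y$.
Hence $f^{-1}(0)$ is open and closed, and $f$ is identically zero.
As $\wt Y$ is connected, the image of $\xi$ is a single cusp, which is fixed by $\phi(\Pi_Y)$.
The stabilizer of this cusp is the image of $G_{k((t))}\simeq\wh\Z(1)\rtimes G_k$, and $1-t$ has a compatible system of $n$-th roots in $k((t))$.
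This proves (b).
\end{proof}

The next theorem extends the case of $\T$ in \cite[Theorem A]{M} to singular sources.

\begin{Thm}\label{subp}
Let $k$ be a sub-$p$-adic field and $Y\in\cS_k$ a seminormal scheme.
Then every open homomorphism $\phi:\Pi_Y\to\Pi_\T$ over $G_k$ is geometric.
\end{Thm}

\begin{proof}
Embed $k$ in a finitely generated extension $L$ of $\Q_p$, and $\kb$ in $\Omega:=\overline L$.
A subscript $\Omega$ will denote base change from $\kb$ to $\Omega$.
Note that $\phi(\Delta_Y)=\phi(\Pi_Y)\cap\Delta_\T$ is open in $\Delta_\T$, which is a free profinite group of rank two.

We first show that there is a $\Delta_Y$-equivariant $\Omega$-morphism $\xi:\wt Y_\Omega\to\wt\T_\Omega$.
The scheme $\wt Y_\Omega$ is connected.
It is a Galois covering, with group $\Pi_Y\times_{G_k}G_L$, of a connected component $Y'$ of $Y\otimes_kL$.
The scheme $Y'$ is seminormal and belongs to $\cS_{\Q_p}$.
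On the other hand, $\wt\T_\Omega$ is a universal covering of $\T_L$.
It is also obtained from a universal covering of $\T_{\Q_p}$ by base change from $\overline\Q_p$ to $\Omega$.
Thus $\phi$ gives a homomorphism
\[\Pi_{Y'}\twoheadrightarrow\Pi_Y\times_{G_k}G_L\longrightarrow\Pi_{\T_L}\longrightarrow\Pi_{\T_{\Q_p}}\]
over $G_{\Q_p}$.
The image of the geometric subgroup contains $\phi(\Delta_Y)$, so it is not procyclic.
By Corollary \ref{dichotomy}, this homomorphism is geometric.
We obtain an equivariant $\Omega$-morphism $\wt{Y'}\to\wt\T_\Omega$, and it factors through the desired $\xi$.

Next we show that $\xi$ is unique.
Let $\xi'$ be another such morphism, and set $u:=\xi^*t$ and $u':=\xi'^*t$.
These are units on $Z:=\wt Y_\Omega/\Delta_Y\in\cS_\Omega$.
We have $u\notin\Omega$, since otherwise $\xi$ would be constant and $\phi(\Delta_Y)$ would be trivial.
For every $n$, the ratio $\xi'^*t^{1/n}/\xi^*t^{1/n}$ is $\Delta_Y$-invariant.
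Thus $u'/u$ is an $n$-th power on $Z$ for every $n$.
It is therefore constant on each irreducible component, hence constant on $Z$.
The same applies to $1-t$.
So there are $a,b\in\Omega^\times$ such that
\[u'=au,\qquad 1-u'=b(1-u).\]
Since $u\notin\Omega$, these equations force $a=b=1$.
Hence $\xi'=\gamma\circ\xi$ for some $\gamma\in\Delta_\T$.
This element centralizes the open subgroup $\phi(\Delta_Y)$ of $\Delta_\T$, so $\gamma=1$.

By uniqueness, $\xi$ commutes with $\Aut(\Omega/\kb)$.
The fixed field of this group is $\kb$, so $\xi^*$ sends $\cO(\wt\T)$ into $\cO(\wt Y)\subset\cO(\wt Y)\otimes_{\kb}\Omega$.
Thus $\xi$ comes from a $\kb$-morphism $\xi_0:\wt Y\to\wt\T$.
For $g\in\Pi_Y$, the morphism $\phi(g)^{-1}\circ\xi_0\circ g$ is again a $\Delta_Y$-equivariant $\kb$-morphism, so it equals $\xi_0$.
\end{proof}

\section{Tripodal rings and anabelian results over sub-$p$-adic fields}\label{rings}

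\begin{Def}\label{deftrip}
For a nonzero $\Q$-algebra $R$, let $S(R)$ be the quotient of the group ring $\Z[R^\times]$ by the ideal generated by the elements
\[[u]+[1-u]-[1]\qquad(u\in\T(R)).\]
We call $R$, or $\Spec R$, \emph{tripodal} if the group $R^\times$ is generated by $\T(R)$ and the natural homomorphism $S(R)\to R$ is an isomorphism.
\end{Def}

In $S(R)$, we have
\begin{equation}\label{three}
[u]+[v]=[u+v]\quad\text{whenever }u,\ v,\ u+v\in R^\times.
\end{equation}
In particular, $[2]=2$ and $[2]+[-1]=1$, so that $[-1]=-1$.
Hence, for any subfield $k\subset R$, the rule $c\mapsto[c]$, $0\mapsto0$ is a ring homomorphism $k\to S(R)$.

\begin{Lem}\label{semilocal}
Every nonzero semilocal $\Q$-algebra $R$ is tripodal.
\end{Lem}

\begin{proof}
For $a\in R$, the element $a+c$ is a unit for all but finitely many $c\in\Q$.
In particular, for $u\in R^\times$, there is $c\in\Q\setminus\{0,1\}\subset\T(R)$ with $cu\in\T(R)$.
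So $\T(R)$ generates $R^\times$.

Define $j:R\to S(R)$ by $j(a):=[a+c]-[c]$, where $c\in\Q^\times$ and $a+c\in R^\times$.
This does not depend on $c$, since (\ref{three}) gives
\[[a+c]-[a+c']=[c-c']=[c]-[c']\qquad(c\neq c').\]
Given $a,a'\in R$, choose $c,c'\in\Q^\times$ such that $a+c$, $a'+c'$, $c+c'$ and $a+a'+c+c'$ are units.
Then (\ref{three}) shows that $j(a+a')=j(a)+j(a')$.
It also shows that $j(u)=[u]$ for $u\in R^\times$.
Since the units generate $R$ additively, $j$ is a surjective ring homomorphism.
Its composite with $S(R)\to R$ is the identity.
\end{proof}

\begin{Prop}\label{nbhd}
Let $k$ be a finitely generated extension of $\Q$, $R_0$ a finitely generated integral $k$-algebra, and $Z\subset\Spec R_0$ a finite set.
Then $Z$ has a tripodal affine open neighborhood in $\Spec R_0$.
\end{Prop}

\begin{proof}
By inverting suitable translates of a set of generators, we may assume that $R_0$ is generated by units.
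We replace $k$ by its algebraic closure in $R_0$.
Then $R_0^\times/k^\times$ is finitely generated, as it embeds in the group of divisors at infinity of a normal compactification.
Choose units $x_1,\dots,x_m$ which generate this group and give a presentation
\[R_0=k[x_1^{\pm1},\dots,x_m^{\pm1}]/(g_1,\dots,g_s).\]
Write each $g_a$ as an ordered sum of monomials with coefficients in $k^\times$.
Let $\mathcal P$ be the finite set consisting of the $x_i$ and all partial sums of all the $g_a$.
Let $R_1$ be the normalization of $R_0$.
We choose $c\in k^\times$ such that, for each $P\in\mathcal P$,
\begin{enumerate}
\item[(a)] $c+P$ lies in no prime belonging to $Z\cup\{(0)\}\cup\mathrm{Ass}_{R_0}(R_1/R_0)$;
\item[(b)] $(c+P)R_1$ is a prime ideal or the unit ideal.
\end{enumerate}
Condition (a) excludes finitely many $c$, and it implies (b) if the image of $P$ in $R_0$ lies in $k$.
Otherwise $P:\Spec R_1\to\mathbb{A}^1_k$ is dominant.
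Over a dense open subset of $\mathbb{A}^1_k$, it is the composite of a morphism with geometrically integral fibers and a connected finite \'etale covering.
By Hilbert's irreducibility theorem, applied to these finitely many coverings, infinitely many $c$ satisfy (b) for all $P$.

Let $R$ be obtained from $R_0$ by inverting all the $c+P$.
By (a), $\Spec R$ contains $Z$.
Moreover, each $c+P$ acts injectively on $R_1/R_0$, so $R\cap R_1=R_0$.
By (b), a unit of $R$ is the product of a monomial in the $c+P$ and a unit $v$ of $R_1$.
Then $v$ and $v^{-1}$ lie in $R\cap R_1=R_0$.
Hence $R^\times$ is generated by $k^\times$, the $x_i$ and the $c+P$.

The elements of $k\setminus\{0,1\}$, as well as $-x_i/c$ and $1+x_i/c$, belong to $\T(R)$.
If $P$ and $P'$ are consecutive partial sums, starting with the empty sum, then $P'-P$ is a unit, so $(c+P)/(c+P')\in\T(R)$.
Therefore $\T(R)$ generates $R^\times$.

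Finally, consider the $k$-algebra homomorphism $j:k[x_1^{\pm1},\dots,x_m^{\pm1}]\to S(R)$ with $j(x_i)=[x_i]$.
By (\ref{three}) and induction on the number of terms, $j(c+P)=[c+P]$ for all $P\in\mathcal P$.
For $P=g_a$, this reads $j(c+g_a)=[c]$, so $j(g_a)=0$.
Thus $j$ factors through $R_0$ and extends to $R$.
The resulting map $R\to S(R)$ is a right inverse of $S(R)\to R$.
It is surjective, since it sends each of our generators $u$ of $R^\times$ to $[u]$.
\end{proof}

For $X\in\cS_k$ and $u\in\T(X)$, we write $u_*:\Pi_X\to\Pi_\T$ for a homomorphism over $G_k$ induced by $u$.

\begin{Prop}\label{transport}
Let $k$ be a sub-$p$-adic field and $X,Y\in\cS_k$.
Suppose that $X=\Spec R$ is tripodal and that $Y$ is seminormal.
Let $\phi:\Pi_Y\to\Pi_X$ be a homomorphism over $G_k$ satisfying one of the following conditions:
\begin{enumerate}
\item[(a)] $\phi$ is open.
\item[(b)] $k$ is a $p$-adic local field, and $\phi^*\kappa(u)\neq0$ for all $u\in\T(R)$.
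\end{enumerate}
Then there is a unique $k$-morphism $r(\phi):Y\to X$ such that
\[\kappa(r(\phi)^*u)=\phi^*\kappa(u)\quad\text{for all }u\in R^\times.\]
\end{Prop}

\begin{proof}
We first check that $u_*\circ\phi$ is geometric for every $u\in\T(R)$.
In case (b), this follows from Corollary \ref{dichotomy}, since $1-u$ and $1-u^{-1}$ also lie in $\T(R)$.
Consider case (a).
If $u$ is transcendental over $k$ at some generic point of $X$, then $u_*$ is open, and Theorem \ref{subp} applies.
Otherwise $u$ is algebraic over $k$.
Then $u_*(\Pi_X)$ fixes a closed point of $\wt\T$, and the constant $\kb$-morphism from $\wt Y$ to this point is equivariant.

By (\ref{kummer}), for each $u\in\T(R)$, there is thus $v\in\T(Y)$ such that
\[\phi^*\kappa(u)=\kappa(v),\qquad\phi^*\kappa(1-u)=\kappa(1-v).\]
Since $\T(R)$ generates $R^\times$ and $\kappa$ is injective, there is a unique group homomorphism $\sigma:R^\times\to\cO(Y)^\times$ with $\kappa\circ\sigma=\phi^*\circ\kappa$.
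It is the identity on $k^\times$, and $\sigma(u)+\sigma(1-u)=1$ for $u\in\T(R)$.
Hence it extends uniquely to a homomorphism of $k$-algebras $R=S(R)\to\cO(Y)$.
\end{proof}

\begin{Thm}\label{relative}
Let $k$ be a sub-$p$-adic field and $X,Y\in\cS_k$.
Suppose that $X$ is semilocal and that $Y$ is seminormal.
Let $\phi:\Pi_Y\to\Pi_X$ be a homomorphism over $G_k$.
Then there is at most one equivariant $\kb$-morphism $\wt Y\to\wt X$.
Moreover, the following hold:
\begin{enumerate}
\item[(i)] If $\phi$ is open, then $\phi$ is geometric.
\item[(ii)] If $k$ is a $p$-adic local field, then $\phi$ is geometric if and only if, for every open normal subgroup $N\subset\Pi_X$ and every $u\in\T(X_N)$, the class $\phi^*\kappa(u)\in H^1(\phi^{-1}(N),\wh\Z(1))$ is nonzero.
\end{enumerate}
\end{Thm}

\begin{proof}
Every $X_N$ is semilocal, hence tripodal by Lemma \ref{semilocal}.
In particular, the ring $\cO(\wt X)$ is generated by its units.
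Uniqueness follows from this, (\ref{kummer}) and the injectivity of $\kappa$.
The condition in (ii) is necessary by (\ref{kummer}) and the injectivity of $\kappa$, because the pull-back of an element of $\T(X_N)$ is different from $1$.

Suppose now that $\phi$ is open, or that it satisfies the condition in (ii).
Proposition \ref{transport} applies to $\phi^{-1}(N)\to N$ for each open normal subgroup $N$.
It gives ring homomorphisms
\[\sigma_N:\cO(X_N)\longrightarrow\cO(Y_{\phi^{-1}(N)}),\]
characterized on units by $\kappa\circ\sigma_N=\phi^*\circ\kappa$.
The Kummer map commutes with restriction to open subgroups and with conjugation.
Hence the $\sigma_N$ are compatible as $N$ varies, and $g\circ\sigma_N=\sigma_N\circ\phi(g)$ for $g\in\Pi_Y$.
Since $\phi$ is a homomorphism over $G_k$, each $\sigma_N$ is the identity on $\kb\cap\cO(X_N)$.
The limit of the $\sigma_N$ defines the required morphism from $\wt Y$ to the affine scheme $\wt X$.
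\end{proof}

\section{Geometric subgroups and absolute anabelian results}\label{abs}

In this section, the base field is $\Q$.
Thus $\Delta_Y$ is the kernel of $\pr:\Pi_Y\to G_\Q$.
Our first goal is the following theorem, which does not depend on the previous sections.

\begin{Thm}\label{kill}
Let $Y\in\cS_\Q$, and let $\psi:\Pi_Y\to G_\Q$ be any open homomorphism.
Then $\psi(\Delta_Y)=\{1\}$.
\end{Thm}

Until the end of its proof, we write
\begin{itemize}
\item $K$ for the number field with $\psi(\Pi_Y)=G_K$;
\item $\chi:G_\Q\to\Z_3^\times$ for the $3$-adic cyclotomic character;
\item $\theta:=(\chi\circ\psi)^2$, a character of $\Pi_Y$ with values in the torsion-free group $1+3\Z_3$;
\item $D_{\wt y}\subset\Pi_Y$ for the stabilizer of a point $\wt y\in\wt Y$.
\end{itemize}
If $F$ is the residue field of the image of $\wt y$ in $Y$, then $D_{\wt y}$ and $D_{\wt y}\cap\Delta_Y$ are the images of $G_F$ and $\Delta_F$.
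In particular, $\pr(D_{\wt y})$ is open.
Only finitely many irreducible components of $\wt Y$ pass through $\wt y$, since the strict henselization at $\wt y$ is noetherian.
Hence:
\begin{itemize}
\item[($*$)] If a generic point $\wt\eta$ of $\wt Y$ specializes to $\wt y$, then $D_{\wt\eta}$ contains an open subgroup of $D_{\wt y}$.
\end{itemize}

We begin with a standard weight argument (cf.\ \cite{KL}).

\begin{Lem}\label{weights}
Let $F$ be a finitely generated extension of $\Q$, and $\epsilon:G_F\to1+3\Z_3$ a character.
Then $\epsilon(\Delta_F)=\{1\}$.
If $\epsilon$ is nontrivial, then, for all sufficiently large $m$, every $G_F$-equivariant homomorphism $\Delta_F\to\Q_3(\epsilon^m)$ is zero.
\end{Lem}

\begin{proof}
Let $\epsilon'$ be a character of $G_F/\Delta_F$, and let $h:\Delta_F\to\Q_3(\epsilon')$ be a nonzero equivariant homomorphism.
Take a smooth projective model of $F$ over its field of constants.
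If $h$ is nonzero on the inertia group of a prime divisor, then $\epsilon'$ agrees with the cyclotomic character on an open subgroup of $G_F/\Delta_F$.
Otherwise, by purity, $\epsilon'$ is a constituent of the rational $3$-adic Tate module of the Albanese variety.

The trivial character is of neither kind, by the Weil bounds.
Applying this to $h=\log\circ\,\epsilon|_{\Delta_F}$ gives the first assertion.
If $\epsilon$ is nontrivial, its powers remain pairwise distinct on every open subgroup.
So only finitely many of them are of one of the two kinds.
\end{proof}

\begin{Lem}\label{nontrivial}
The character $\theta$ is nontrivial on $D_{\wt y}$ for every $\wt y\in\wt Y$.
\end{Lem}

\begin{proof}
By Lemma \ref{weights}, $\theta|_{D_{\wt y}}$ factors through the open subgroup $\pr(D_{\wt y})$ of $G_\Q$.
If a generic point $\wt\eta$ specializes to $\wt y$, then ($*$) shows that the characters obtained from $\wt\eta$ and $\wt y$ agree on an open subgroup of $G_\Q$.
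Since $1+3\Z_3$ is torsion-free, one is trivial if and only if the other is.
Triviality depends only on the image of the point in $Y$, which is connected and noetherian.
So, if the lemma fails, $\theta$ is trivial on every $D_{\wt y}$.

Suppose that this is the case.
Let $F$ be the residue field of a generic point of $Y$.
There is an extension $F'/F$ of degree at most two such that $\chi\circ\psi$ is trivial on $G_{F'}$.
The image of $G_{F'}$ under $\psi$ is then $G_E$ for a field $E\subset\overline\Q$ containing all $3$-power roots of unity.
By Kummer theory, the map $\Hom(G_E,\Z_3)\to\Hom(G_E,\Z/3\Z)$ is surjective.
Its source embeds in $\Hom(G_{F'},\Z_3)$.
This is a finitely generated $\Z_3$-module, by Lemma \ref{weights} and class field theory for the field of constants of $F'$.
Hence $\Hom(G_E,\Z/3\Z)$ is finite.
As $[F':F]$ is prime to $3$, it follows that the composite
\[H^1(G_K,\Z/3\Z)\stackrel{\psi^*}{\longrightarrow}H^1(Y,\Z/3\Z)\longrightarrow\bigoplus_FH^1(G_F,\Z/3\Z)\]
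has finite image, where $F$ runs through the residue fields of the generic points of $Y$.

The first group is infinite, and $\psi^*$ is injective.
The second arrow has finite kernel.
Indeed, if $\nu$ is the normalization of $Y$, this kernel is a quotient of the group of global sections of the constructible sheaf $\nu_*(\Z/3\Z)/(\Z/3\Z)$.
This is a contradiction.
\end{proof}

When $Y$ is singular, the groups $D_{\wt y}$ need not generate $\Pi_Y$.
The next lemma controls the remaining elements.

\begin{Lem}\label{cocycle}
Let $\Pi'\subset\Pi_Y$ be an open subgroup.
Then the following holds for all sufficiently large $m$.
If $c:\Pi'\to\Q_3(\theta^m)$ is a cocycle which is not a coboundary, then $c(g)=0$ and $\theta(g)=1$ for all $g\in\Pi'\cap\Delta_Y$.
\end{Lem}

\begin{proof}
Replacing $Y$ by $Y_{\Pi'}$, we may assume that $\Pi'=\Pi_Y$.
By Lemma \ref{nontrivial}, we may take $m$ so large that the conclusion of Lemma \ref{weights} holds for $\theta$ at all generic points of $Y$.
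After scaling, $c$ takes values in $\Z_3$.
Consider the homomorphism to the affine group
\[\rho:\Pi_Y\to\Z_3\rtimes\Z_3^\times,\qquad\rho(g)(a):=\theta(g)^ma+c(g)\quad(a\in\Q_3).\]
By assumption, $\rho(\Pi_Y)$ has no fixed point in $\Q_3$.
We have to show that $\rho(\Delta_Y)=\{1\}$.

By the choice of $m$, $\rho$ kills $D_{\wt\eta}\cap\Delta_Y$ for every generic point $\wt\eta$ of $\wt Y$.
These points form finitely many $\Pi_Y$-orbits.
So there is an open normal subgroup $W\subset G_\Q$ contained in all the $\pr(D_{\wt\eta})$.
Then $\rho|_{D_{\wt\eta}}$ induces a homomorphism $\rho_{\wt\eta}:W\to\Z_3\rtimes\Z_3^\times$.
For $g\in\Pi_Y$, with $\overline g:=\pr(g)$, we have
\begin{equation}\label{conj}
\rho_{g\wt\eta}(w)=\rho(g)\,\rho_{\wt\eta}(\overline g^{-1}w\overline g)\,\rho(g)^{-1}.
\end{equation}

We claim that $\rho_{\wt\eta}$ does not depend on $\wt\eta$.
Suppose first that $\wt\eta_1$ and $\wt\eta_2$ have a common specialization.
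By ($*$), $\rho_{\wt\eta_1}$ and $\rho_{\wt\eta_2}$ agree on an open normal subgroup $W_0\subset W$.
Their linear parts take values in $1+3\Z_3$, so they agree on $W$.
The difference of their translation parts is a cocycle vanishing on $W_0$, so its values are $W_0$-invariant.
By Lemma \ref{nontrivial}, the linear part is nontrivial on $W_0$.
Hence $\rho_{\wt\eta_1}=\rho_{\wt\eta_2}$.

Now fix $r\geq1$.
By (\ref{conj}), there is an open normal subgroup $W_r$ of $G_\Q$, contained in $W$, on which all the $\rho_{\wt\eta}$ are trivial modulo $3^r$.
Set
\[N:=\{g\in\Pi_Y\mid\overline g\in W_r,\ \rho(g)\equiv1\bmod3^r\}.\]
Again by (\ref{conj}), $\rho_{\wt\eta}$ modulo $3^r$ depends only on the image of $\wt\eta$ in $Y_N$.
By flatness, two irreducible components of $Y_N$ which meet lift to irreducible components of $\wt Y$ which meet.
Since $Y_N$ is connected and noetherian, $\rho_{\wt\eta}$ modulo $3^r$ is independent of $\wt\eta$.
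As $r$ is arbitrary, the claim follows.

Set $\Lambda:=\rho_{\wt\eta}(W)$.
By the claim and (\ref{conj}), $\rho(\Pi_Y)$ normalizes $\Lambda$ and $\rho(\Delta_Y)$ centralizes $\Lambda$.
Some element of $\Lambda$ has nontrivial linear part, hence a unique fixed point $a\in\Q_3$.
Suppose that $\rho(g)\neq1$ for some $g\in\Delta_Y$.
Then $\rho(g)$ fixes $a$, and it fixes no other point.
Since $\Lambda$ commutes with $\rho(g)$, it fixes $a$.
So $a$ is the unique fixed point of $\Lambda$, and it is fixed by $\rho(\Pi_Y)$.
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kill}]
Let $L\supset K$ be a totally imaginary finite Galois extension of $\Q$.
Set $\Gamma:=\Gal(L/\Q)$ and $\Pi':=\psi^{-1}(G_L)$.
Take $m$ as in Lemma \ref{cocycle}, and set
\[\mathcal H:=H^1(G_L,\Q_3(2m)).\]

We first check that $\Gamma$ acts faithfully on $\mathcal H$.
(The analogous fact for trivial coefficients is used in \cite{O2}.)
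Let $\iota\in\Gamma$ be a complex conjugation and $M$ a finite-dimensional representation of $\Gamma$ over $\Q_3$.
Tate's global Euler characteristic formula \cite[(8.7.4)]{NSW} gives
\[\dim(\mathcal H\otimes M)^\Gamma=\dim H^1(G_\Q,M(2m))\geq\dim M^{\iota=-1}.\]
Hence every irreducible constituent of the self-dual representation $\mathrm{Ind}_{\langle\iota\rangle}^\Gamma(\mathrm{sign})$ occurs in $\mathcal H$.
This induced representation is faithful, so $\mathcal H$ is faithful.

Since $\Pi'\to G_L$ is surjective, $\psi^*:\mathcal H\to H^1(\Pi',\Q_3(\theta^m))$ is injective.
It is compatible with the conjugation actions of $\Pi_Y$.
Let $c$ be a cocycle representing a nonzero class in its image, and let $g\in\Delta_Y$.
By Lemma \ref{cocycle}, $c$ and $\theta$ are trivial on $\Pi'\cap\Delta_Y$.
As $\theta$ takes values in a torsion-free group, $\theta(g)=1$.
For $h\in\Pi'$, we have $g^{-1}hg\in h\cdot(\Pi'\cap\Delta_Y)$.
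Therefore
\[(g\cdot c)(h)=\theta(g)^mc(g^{-1}hg)=c(h).\]
So $\psi(\Delta_Y)$ acts trivially on $\mathcal H$, and hence lies in $G_L$.
Since $L$ is arbitrary, $\psi(\Delta_Y)=\{1\}$.
\end{proof}

We now use the case of number fields.

\begin{Thm}[{\cite[Theorem 1.1]{O2}; \cite{U} for isomorphisms}]\label{Uchida}
Let $K_1$ and $K_2$ be number fields, and $\alpha:G_{K_1}\to G_{K_2}$ an open homomorphism.
Then there is a unique field isomorphism $j:\overline K_2\to\overline K_1$ such that $g\circ j=j\circ\alpha(g)$ for all $g\in G_{K_1}$.
\end{Thm}

\begin{Cor}\label{overQ}
Let $X,Y\in\cS_\Q$, and let $\phi:\Pi_Y\to\Pi_X$ be an open homomorphism.
Then there is a unique $\phi$-equivariant isomorphism between the algebraic closures of $\Q$ in $\cO(\wt X)$ and in $\cO(\wt Y)$.
If these are identified by it, then $\phi$ is a homomorphism over $G_\Q$.
\end{Cor}

\begin{proof}
By Theorem \ref{kill}, applied to $\pr\circ\phi$, we have $\phi(\Delta_Y)\subset\Delta_X$.
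Apply Theorem \ref{Uchida} to the induced homomorphism $\Pi_Y/\Delta_Y\to\Pi_X/\Delta_X$.
Note that, if $\phi$ is an isomorphism, then so is the induced homomorphism, by Theorem \ref{kill} applied to $\pr\circ\phi^{-1}$.
In that case \cite{U} suffices.
\end{proof}

\begin{Thm}\label{absolute}
Let $X,Y\in\cS_\Q$.
Suppose that $X$ is semilocal and that $Y$ is seminormal.
Then, for every open homomorphism $\phi:\Pi_Y\to\Pi_X$, there is a unique equivariant morphism of schemes $\wt Y\to\wt X$.
Consequently, Theorem \ref{mainA} holds.
\end{Thm}

\begin{proof}
Make the identification of Corollary \ref{overQ}.
By its uniqueness, every equivariant morphism $\wt Y\to\wt X$ is a $\overline\Q$-morphism.
So the first assertion follows from Theorem \ref{relative} for $k=\Q$.
This proves Theorem \ref{mainA} (i).

In the situation of Theorem \ref{mainA} (ii), the morphisms attached to $\phi$ and $\phi^{-1}$ are mutually inverse, by uniqueness.
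This gives the bijection.
Finally, let $R$ be a local ring essentially of finite type over $\Q$.
The seminormalization of $R_{\mathrm{red}}$ is again such a ring, and its spectrum maps to $\Spec R$ by a finite universal homeomorphism.
So it has the same fundamental group as $R$ \cite[IX, 4.10]{SGA}.
The last assertion of Theorem \ref{mainA} thus follows from (ii).
\end{proof}

\begin{Thm}\label{finitetype}
Let $X,Y\in\cS_\Q$.
Suppose that $X$ is tripodal and that $Y$ is seminormal.
Then one can attach to every open homomorphism $\phi:\Pi_Y\to\Pi_X$ a morphism $r(\phi):Y\to X$ with the following properties:
\begin{enumerate}
\item[(i)] $r(\phi)$ depends only on the $\Pi_X$-conjugacy class of $\phi$.
\item[(ii)] If $\phi$ is induced by a morphism $f$, then $r(\phi)=f$.
\item[(iii)] $r(\phi\circ\phi')=r(\phi)\circ r(\phi')$ whenever the right-hand side is defined.
\end{enumerate}
In particular, Theorem \ref{mainC} (ii) holds.
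\end{Thm}

\begin{proof}
Corollary \ref{overQ} attaches to $\phi$ a map
\[\phi^*:H^1(\Pi_X,\wh\Z(1))\to H^1(\Pi_Y,\wh\Z(1)).\]
By the uniqueness in that corollary, this map is compatible with composition, and it is the usual pull-back when $\phi$ is induced by a morphism.
In particular, it is the identity for an inner automorphism.
Let $r(\phi)$ be the morphism given by Proposition \ref{transport}.
Properties (i)--(iii) follow from its characterization by Kummer classes.
If $X$ and $Y$ are both tripodal and seminormal and $\phi$ is an isomorphism, then $r(\phi^{-1})$ is inverse to $r(\phi)$, by (ii) and (iii).
\end{proof}

\begin{Rem}
The difference between Theorems \ref{absolute} and \ref{finitetype} is that every finite \'etale covering of a semilocal scheme is again tripodal, whereas Proposition \ref{nbhd} says nothing about coverings.
In the other direction, Zariski localization cannot be replaced by henselization or completion in Theorem \ref{mainA}, since the fundamental group of a henselian local ring is the absolute Galois group of its residue field.
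\end{Rem}

\end{document}
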